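\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{OP}[Theorem]{Open Problem}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ex}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\ind}{\mathbf{1}}
\begin{document}

\title{The Scaling Limit of the Largest Common Subtree of Random Leaf-Labeled Binary Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\kappa_n$ be the size of the largest common subtree (maximum agreement subtree) of two independent uniform binary trees with $n$ labeled leaves. The best previous bounds on its order were $n^{0.4464}$ and $n^{1/2-\eps}$. We prove that there is an exponent $\beta$ for which $n^{-\beta}\kappa_n$ converges to a positive, non-degenerate limit, a function of two independent Brownian trees. This gives $\Ex\kappa_n\sim cn^\beta$ and proves a conjecture of Aldous. We also show that $\beta>0.46$. The exact value of $\beta$ remains open.
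\end{abstract}

\section{Introduction}

A \emph{leaf-labeled binary tree} is a finite unrooted tree whose vertices have degree 1 or 3 and whose leaves carry distinct labels. A set of labels induces a smaller tree of the same kind: span those leaves and suppress the vertices of degree 2. If two trees induce the same tree on some set of labels, that tree is a \emph{common subtree}. The number of leaves of a largest common subtree is used in phylogenetics to measure how well two trees agree.

Write $\kappa_n$ for this number when the trees are independent and uniform on the label set $\{1,\dots,n\}$. The following is known; see \cite{baumler} for a recent account.
\begin{itemize}
\item A first moment calculation gives the upper bound $O(n^{1/2})$ \cite{bryant}. This order is attained if the two trees are required to have the same unlabeled shape \cite{misra}.
\item The exponent in the lower bound for $\Ex\kappa_n$ was raised from $1/8$ \cite{bernstein} to $0.366$ by Aldous \cite{aldous}, and then to $0.4464$ by Khezeli \cite{khezeli}.
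\item Budzinski and S\'enizergues \cite[Theorem 1]{BS} proved that
\begin{equation}\label{BS}
\Pr(\kappa_n<n^{1/2-\eps})\to1\quad\text{for some }\eps>0 .
\end{equation}
\end{itemize}
These results leave open whether a growth exponent exists. Aldous raised that question, and conjectured further that $\kappa_n/\Ex\kappa_n$ has a non-degenerate limit distribution \cite[Conjecture 6]{aldous}. We settle both.

Take two independent Brownian continuum random trees $\TT,\TT'$ of mass 1, and sample an i.i.d.\ sequence of leaves from each. The first $n$ leaves induce two independent uniform trees, so all the $\kappa_n$ are now defined on one probability space.

\begin{Theorem}\label{T:1}
There are a constant $\beta\in(0,1/2)$ and a random variable $X$, a function of $(\TT,\TT')$, such that
\[ n^{-\beta}\kappa_n\to X\quad\text{almost surely and in $L^p$ for every }p<\infty. \]
The limit is almost surely positive and has unbounded support. In particular $\Ex\kappa_n\sim(\Ex X)\,n^\beta$, and $\kappa_n/\Ex\kappa_n$ has a non-degenerate limit distribution.
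\end{Theorem}

\begin{Theorem}\label{T:2}
The exponent satisfies $\beta>0.46$.
\end{Theorem}

The inequality $\beta<1/2$ is deduced from (\ref{BS}), and we do not improve that bound numerically. What remains is

\begin{OP}
Determine $\beta$.
\end{OP}

\subsection{Background and related methodology}

Aldous \cite{aldous} builds a common subtree by cutting each tree into three at a random branchpoint, matching the pieces, and recursing. Khezeli \cite{khezeli} cuts at centroids, keeping track of pieces with one or two distinguished leaves. Both constructions are tractable because the matched pieces are again independent uniform trees. The pieces of an \emph{optimal} common subtree have no such property. Our starting point is that Aldous's randomized algorithm reproduces a coarse version of any common subtree with not too small a probability. We use it as a reference measure for the optimum. As in \cite{BS}, we work with Brownian trees and their regions.

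To pass from the order of magnitude to convergence, we take the best constant in an inequality between two candidate limits, and improve it by a local modification. This plan comes from the uniqueness proofs for the Liouville quantum gravity metric by Gwynne and Miller \cite{GM} and Ding and Gwynne \cite{DG}. Forcing an optimizer through a favorable pattern goes back, in first-passage percolation, to van den Berg and Kesten \cite{BK}. We use no results from those papers. An extra difficulty here is that changing a small part of $\TT$ changes the problem along a whole strip of $\TT\times\TT'$.

\subsection{Outline proof of Theorem \ref{T:1}}

Replace the $n$ labels by a Poisson process of intensity $\lambda$ on $\TT\times\TT'$, and let $M_\lambda$ be the size of the largest common subtree.

Section \ref{sec:prelim} cuts a common subtree into cells of a prescribed area. It shows that these behave like independent Brownian pairs, up to a bounded entropy cost per cell on average. Section \ref{sec:order} deduces that $\Ex M_\lambda$ is both sub- and supermultiplicative up to constants, and so has order exactly $\lambda^\beta$.

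Section \ref{sec:conv} compares $A=\lambda^{-\beta}M_\lambda$ with $B=(\lambda')^{-\beta}M_{\lambda'}$ as $\lambda,\lambda'\to\infty$. Let $\rho$ be the best constant for which $B\ge\rho A$ holds asymptotically. If the inequality is often strict in small cells, a grafting argument shows that the optimizer for $A$ uses many such cells, and $\rho$ can be increased. So $B\approx\rho A$ in small cells. This passes to all larger scales and forces $\rho=1$.

Theorem \ref{T:2} is proved in section \ref{sec:046} by an explicit greedy matching.

\section{Preliminaries}\label{sec:prelim}

Constants $c,C>0$ may change from line to line. The letter $Z$ denotes a nonnegative random variable with $\Ex e^Z\le C$. It may depend on numerical parameters, but not on the set of points or family of rectangles under discussion.

\subsection{The continuous model}

A \emph{Brownian tree of mass $a$} is the real tree coded by a Brownian excursion of duration $a$, with its mass measure $|\cdot|$. Only the branching structure and the measure matter here, so multiplying the measure by a constant gives another Brownian tree. A \emph{$j$-marked} tree, for $j\in\{0,1,2\}$, carries $j$ independent random leaves called \emph{marks}.

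A finite set of at least two leaves, including the marks, induces a binary tree, its \emph{shape}. Removing the marks and the branchpoints of the shape leaves one \emph{block} for each edge. A block is 2-marked by the ends of its edge. We use the following fact (\cite{aldous94}; see \cite[Section 2.3]{BS} for this form).
\begin{quote}
(B) For $k\ge2$ independent random leaves the shape is uniform. The relative masses of the $2k-3$ blocks are Dirichlet$(\frac12,\dots,\frac12)$, independently of the shape. Given the shape and masses, the blocks are independent 2-marked Brownian trees.
\end{quote}

A \emph{region} is a component of the complement of the marks and finitely many branchpoints that has at most two boundary points. There are countably many regions. Given an infinite sequence of random leaves, each region is a block for some finite subsample. A region whose boundary is a single branchpoint is a \emph{pendant subtree}.

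Given a shape and a region $V$, the blocks meeting $V$ make up a region, the \emph{hull} of $V$, and at most two of them are not contained in $V$. Indeed, at a branchpoint of the shape, $V$ meets all three adjacent blocks if it contains that point, and at most one otherwise. If $V$ meets several blocks, distinct boundary points of the hull are reached through distinct boundary points of $V$. A block that meets $V$ without lying in $V$ contains a boundary point of $V$.

\paragraph{Pairs of trees.}
A \emph{Brownian pair} consists of two independent $j$-marked Brownian trees $\TT,\TT'$. We call the product measure \emph{area}, and write $x=|\TT||\TT'|$. A \emph{point} is a pair of leaves. A \emph{rectangle} is a product of two regions, its \emph{sides}. Rectangles are \emph{separated} if their first sides are disjoint and their second sides are disjoint.

A finite set $\gamma$ of points \emph{agrees} if, together with the marks, its first and second coordinates have the same labeled shape. Subsets of agreeing sets agree. The common shape matches branchpoints of $\TT$ with branchpoints of $\TT'$. Products of matched blocks are the \emph{cells} of $\gamma$, and are 2-marked. Products of matched regions cut out by these branchpoints are \emph{$\gamma$-rectangles}, and are marked by their boundary points. If there are fewer than two points and marks in all, the whole space counts as the only cell. Since a shape is determined by its pieces, we have two gluing rules.
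\begin{quote}
(G1) If $S$ agrees, then $S\cup\gamma$ agrees if and only if each point of $\gamma$ lies in a cell of $S$ and the part of $\gamma$ in each cell agrees there.

(G2) If $\gamma$ agrees, its part in a $\gamma$-rectangle agrees there. Replacing its parts in separated $\gamma$-rectangles by any sets that agree there, for instance single points, gives an agreeing set.
\end{quote}

Take a unit rate Poisson process on $\TT\times\TT'\times(0,\infty)$, and let $\Pi_\lambda$ consist of the points that arrive by time $\lambda$. Let $M_\lambda$ be the largest size of an agreeing subset of $\Pi_\lambda$. The \emph{optimal set} is such a subset, with ties broken by order of arrival. We write $M_\lambda(Q)$ for the same quantity within a marked rectangle $Q$, and $M^0_\lambda$ when marks are ignored.

The law of $M_\lambda$ depends only on $j$ and $y=\lambda x$. Write $f_j(y)$ for its mean, and put $f=f_2$. Let $\psi(y)$ be the least number with $\Ex\exp(M^0_\lambda/\psi(y))\le2$. Then
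\[ 1-e^{-y}\le f(y)\le f_1(y)\le f_0(y)\le\min(y,\psi(y)). \]
By superposition of Poisson processes, $f$ and $\psi$ are nondecreasing and subadditive.

A \emph{random split} of a 2-marked pair replaces it by the three cells of one uniform point. This is the step of the algorithm in \cite{aldous}. By (B), these cells are independent Brownian pairs given their masses. Their relative areas are $L_i=Y_iY_i'$, where $Y$ and $Y'$ are independent Dirichlet$(\frac12,\frac12,\frac12)$ vectors.

\begin{Lemma}\label{L:growth}
For $y>0$ and $0<\eps\le1$ we have $\eps f(y)\le f(\eps y)\le C\eps^{1/3}f(y)$.
\end{Lemma}
\begin{proof}
The first inequality follows by thinning. For the second, (G1) gives $f(y)\ge3\Ex f(yL_1)$. Since $3\Ex L_1^{1/3}=3(3/5)^2>1$, there is $\delta>0$ with $3\Ex[L_1^{1/3};\ \delta\le L_1\le1-\delta]\ge1$. So $\phi(y)=y^{-1/3}f(y)$ satisfies $\phi(y)\ge\inf_{[\delta y,(1-\delta)y]}\phi$. By induction, every $y'\ge y$ satisfies $\phi(y')\ge\inf_{[y,y/\delta]}\phi\ge\delta^{1/3}\phi(y)$.
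\end{proof}

\subsection{Covering an agreeing set}

A \emph{transversal} of a family of rectangles consists of one point from each. A \emph{frame} is a finite separated family all of whose transversals agree. They then all have the same shape, because the other points and the marks lie beyond the at most two boundary points of any given side. By (G2), separated $\gamma$-rectangles form a frame.

Let $N(m)$ be the largest size of a frame whose rectangles all have area at least $m$, and set
\[ W(m)=\max_{l=0,1,2,\dots}2^{l/4}N(2^lm). \]
The whole space is a frame of size one. Together with the Cauchy--Schwarz inequality this gives, for $m\le x$,
\begin{equation}\label{Wdet}
(x/2m)^{1/4}\le W(m)\le(x/m)^{1/2}.
\end{equation}

Fix $m\le x$. Call a rectangle \emph{thin} if its area is less than $m$, and \emph{fat} otherwise. For an agreeing set $\gamma$, choose a maximal separated family $F_1,\dots,F_k$ of inclusion-minimal fat $\gamma$-rectangles. We call these the \emph{sites} of $\gamma$ at scale $m$. Note that $1\le k\le N(m)$.

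\begin{Lemma}\label{L:cover}
(a) The points of $\gamma$ in a $\gamma$-rectangle that meets at most $t$ sites can be covered by $C(t+1)$ thin rectangles.

(b) If $\gamma$ can be covered by $r\ge1$ thin rectangles, then $k\le Cr$.

(c) Let $q\ge2$ be an integer and suppose $k\ge2q$. There is a family $\FF$ of at least two sites such that the part $\gamma^*$ of $\gamma$ outside them has at least $(1-1/q)\#\gamma$ points, and the following holds. For each transversal $S$ of $\FF$, the set $S\cup\gamma^*$ agrees, and the part of $\gamma^*$ in each cell of $S$ can be covered by $Cq$ thin rectangles.
\end{Lemma}
\begin{proof}
(a) Cut the shape at the boundary points of the given rectangle and of the sites it meets. Cut at one further branchpoint inside each of those sites that has more than one cell. Finally cut at the branchpoints of the tree spanned by all these points and the marks. This divides the given rectangle into $O(t+1)$ $\gamma$-rectangles. Those strictly inside a site are thin by minimality, and those meeting no site are thin by maximality. The others are single cells, which contain at most two points of $\gamma$, and each point lies in a thin rectangle.

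(b) Call an edge of the shape special if it ends at a mark, or if the closure of one of its two blocks contains a boundary point of a side of a covering rectangle. There are at most $12r+2$ special edges. A component of non-special edges that reaches a leaf of the shape lies inside one covering rectangle, so it contains no site. Any other component, with $s$ edges, has $s+3$ incidences with special edges. These components therefore have at most $2(12r+2)$ edges in all. Each site contains one of these edges or a special edge.

(c) Root the shape at a leaf and list its edges in depth-first order. The edges of a $\gamma$-rectangle form at most three intervals of the list. Number the sites in order of their first edges. Let $\FF$ be the residue class modulo $q$ that contains the fewest points of $\gamma$. Then $S\cup\gamma^*$ agrees by (G2).

Let $V$ be the first side of a cell of $S$. Its hull in the shape of $\gamma$ is the first side of a $\gamma$-rectangle $\hat Q$. A member of $\FF$ meeting $\hat Q$ either contains a boundary point of $\hat Q$, or contains one of the two hull blocks not inside $V$, or has its point of $S$ in $V$. So at most six members of $\FF$ meet $\hat Q$. By the interval property at most $9q$ sites have their first edge in $\hat Q$, and at most two other sites meet it. Now apply (a).
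\end{proof}

Let $T(m)$ be the maximum of $M^0_\lambda(Q)$ over all thin rectangles $Q$ of the unmarked pair.

\begin{Lemma}\label{L:thin}
For all $m,x,\lambda>0$ we have $\Ex\exp\big(T(m)/9\psi(\lambda m)\big)\le(2+x/m)^C$. Hence
\[ T(m)\le C\psi(\lambda m)\big(\log(2+x/m)+Z\big). \]
\end{Lemma}
\begin{proof}
By scaling we may assume both masses are 1. The case $m>1$ is immediate, so let $m\le1$. Sample $K=\lceil100/m^2\rceil$ leaves in each tree, using uniform times on the coding circles. Given the trees, with probability at least $1/2$ all gaps between sample times are at most $m/2$. A block is contained in the image of two gaps, so all blocks then have mass at most $m$.

On this event, the hulls of the sides of a thin rectangle $V\times V'$ form a rectangle of area at most $(|V|+2m)(|V'|+2m)\le9m$. Each hull is a block for a subsample of at most four leaves. There are $O(K^8)$ ways to specify two subsamples and a block of each. For each fixed choice, (B) gives a Brownian pair conditionally on the masses. Sum the exponential moments over these choices, restricted to area at most $9m$, and use $\psi(9\lambda m)\le9\psi(\lambda m)$.
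\end{proof}

\subsection{A key calculation}

The next result lets us treat the cells of a frame as Brownian, even when the frame is chosen after seeing the trees and the Poisson process. We write $\Ex_S$ for the average over a uniform transversal $S$, with everything else fixed.

\begin{Proposition}\label{P:key}
Let $g$ be a function of a 2-marked pair and its Poisson process, such that $\Ex e^g\le2$ for Brownian pairs of any given masses. There is a variable $Z$ such that, almost surely, every frame of $k\ge2$ rectangles of area at least $m$ satisfies
\[ \Ex_S\sum_{Q\text{ cell of }S}\Big(g(Q)+\tfrac14\log_+\frac m{|Q|}\Big)\le C\sqrt{kW(m)}+Z . \]
\end{Proposition}
\begin{proof}
Let $\theta$ be a finite ordered ternary tree with $|\theta|$ internal nodes. Add $2-j$ uniform points as extra marks. Then perform a random split at each internal node $v$ of $\theta$, obtaining a cell $Q_v$ for every node. Put
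\[ \Psi_\theta=\sum_{v\text{ leaf}}g(Q_v)+\frac14\sum_{v\ne\text{root}}\log\frac{|Q_{\text{parent}(v)}|}{|Q_v|}. \]
Since $\Ex(L_1L_2L_3)^{-1/4}<\infty$, (B) gives $\Ex e^{\Psi_\theta}\le2C_1^{|\theta|}$ for a constant $C_1$. There are at most $7^n$ trees with $|\theta|=n$. Writing $\omega$ for the pair of trees and the Poisson process, we may therefore take
\[ Z=\log\Big(1+\sum_\theta(8C_1)^{-|\theta|}\,\Ex[e^{\Psi_\theta}\mid\omega]\Big). \]

Now fix a frame. Use $2-j$ points of $S$ as the extra marks, and use the others for splits, in the following order. Suppose a cell holds $t$ unused points. They lie in subtrees hanging from the path between its marks. Choose a subtree with at most $t/2$ points on each side of it, descend in it always to the branch with more points, and split at the point reached. Two of the new cells hold at most $t/2$ points. In the third, every hanging subtree holds at most $t/2$ points. So the counts halve at least every two generations.

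The resulting tree $\theta$, and the assignment of rectangles to its nodes, depend only on the shape, and hence not on $S$. The rectangle used at an internal node $v$ lies in $Q_v$, so $|Q_v|\ge m$. Thus the sum in the statement is at most $\Psi_\theta$. The law of $S$ has density at most $(x/m)^{2-j}\prod_{v\text{ internal}}(|Q_v|/m)$ with respect to random splitting along $\theta$. By Jensen's inequality,
\[ \Ex_S\Psi_\theta\le Z+Ck+2\log(x/m)+\Ex_S\sum_{v\text{ internal}}\log(|Q_v|/m). \]
The internal nodes holding between $2^i$ and $2^{i+1}-1$ points form two antichains, each of size at most $2^{-i}k$. The cells of an antichain form a frame, so at most $2^{-l/4}W(m)$ of them have area at least $2^lm$. The last sum is therefore at most
\begin{equation}\label{cost}
2\sum_{i,l\ge0}\min\big(2^{-i}k,\,2^{-l/4}W(m)\big)\le C\sqrt{kW(m)} .
\end{equation}
The terms $k$ and $\log(x/m)$ obey the same bound, by $k\le W(m)$ and (\ref{Wdet}).
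\end{proof}

\section{The order of magnitude}\label{sec:order}

Unless otherwise stated, the number of marks in this section is arbitrary.

\subsection{Upper bounds}

\begin{Proposition}\label{P:upper}
Let $m\le x$. Every agreeing $\gamma\subset\Pi_\lambda$ that can be covered by $r$ rectangles of area less than $m$ satisfies
\[ \#\gamma\le C\psi(\lambda m)\big(\sqrt{rW(m)}+Z\big). \]
Every agreeing set has such a cover with $r\le Ck\le CN(m)$, where $k$ is its number of sites.
\end{Proposition}
\begin{proof}
The last sentence is Lemma \ref{L:cover}(a). If $k<4$ then $\#\gamma\le CT(m)$, and the bound follows from Lemma \ref{L:thin} and (\ref{Wdet}).

Otherwise apply Lemma \ref{L:cover}(c) with $q=2$. A thin rectangle meets a cell $Q$ in a thin rectangle of $Q$. So $\#\gamma\le C\sum_QT_Q$, where $Q$ runs over the cells of any transversal and $T_Q$ is $T(m)$ computed in $Q$. By Lemma \ref{L:thin}, Proposition \ref{P:key} applies to
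\[ g(Q)=T_Q/9\psi(\lambda m)-C\log(2+|Q|/m). \]
The at most $2k+1$ cells form a frame, so $\sum_Q\log(2+|Q|/m)\le C\sqrt{kW(m)}$ as in (\ref{cost}). Finally, $k\le Cr$ by Lemma \ref{L:cover}(b).
\end{proof}

We twice use the following consequence of uniform integrability.
\begin{quote}
(U) If $g\ge0$, $\Ex e^{2g}\le C$, and $\Ex g$ is small enough in terms of $C$, then $\Ex e^g\le2$.
\end{quote}

\begin{Proposition}\label{P:tails}
For $y=\lambda x\ge1$ we have $\psi(y)\le Cf(y)$. Moreover, for every $t>0$, the expectation $\Ex\exp(tM^0_\lambda/f(y))$ is bounded over $y\ge1$.
\end{Proposition}
\begin{proof}
Take $j=0$, $\lambda=1$ and $x=y$. Let $K(y)=\sup_{1\le y'\le y}\psi(y')/f(y')$, which is finite. For $K\ge K(y)$ put $Y=M_1^0/Kf(y)$. Apply Proposition \ref{P:upper} with $m=\eps y\ge1$. With (\ref{Wdet}) and Lemma \ref{L:growth} it gives
\begin{equation}\label{Y}
Y\le C\eps^{1/3}(\eps^{-1/2}+Z).
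\end{equation}
Fixing $\eps$ small, we get $\Ex e^{4Y}\le C$ for large $y$.

Next consider the sites of the optimal set at scale $m=\delta y\ge1$. If there is only one, then $M^0_1\le CT(m)$. Otherwise, two uniform points fall in the first two sites with probability at least $\delta^2$. When they do, we can use them as marks, after deleting the at most $CT(m)$ optimal points in those sites. Hence $f_0(y)\le C\Ex T(\delta y)+\delta^{-2}f(y)$, and Lemmas \ref{L:growth} and \ref{L:thin} give
\[ \Ex Y\le C\delta^{1/3}\log(2+1/\delta)+\delta^{-2}/K. \]
By (U) there are constants $K_0,y_0$ such that $\Ex e^{2Y}\le2$ whenever $K\ge K_0$ and $y\ge y_0$. This says that $\psi(y)\le Kf(y)/2$. Consequently $K(y)\le\max(K(y_0),K_0,K(y)/2)$, so $K(y)$ is bounded.

The second assertion follows from (\ref{Y}) with $\eps$ small in terms of $t$. For $y\le1/\eps$, bound $M^0_1$ by the number of Poisson points.
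\end{proof}

A Poisson process of intensity $1/m$ hits each fat rectangle with probability more than $1/2$. So $\Ex N(m)\le2f_0(x/m)$. Summing over dyadic scales with Lemma \ref{L:growth} gives
\begin{equation}\label{EW}
\Ex W(m)\le Cf(x/m),\qquad m\le x.
\end{equation}

\subsection{Lower bounds}

Proposition \ref{P:tails} and the Paley--Zygmund inequality give
\begin{equation}\label{PZ}
\Pr\big(M_\lambda\ge f(\lambda x)/2\big)\ge c,\qquad\lambda x\ge1 .
\end{equation}
Apply this to the conditionally independent cells produced by a large fixed number of generations of random splits, and use $f(\delta y)\ge\delta f(y)$. We find that for each $\eta>0$ there is $\eps>0$ with
\begin{equation}\label{lowtail}
\Pr\big(M_\lambda<\eps f(\lambda x)\big)\le\eta,\qquad\lambda x\ge1/\eps .
\end{equation}

\begin{Proposition}\label{P:lower}
For each $t\ge1$ there is $c_t>0$ such that, for $m\le x$ and $\lambda m\ge1/c_t$,
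\[ M_\lambda\ge c_tf(\lambda m)\Big(N(m)-1-\frac{W(m)+Z}t\Big). \]
\end{Proposition}
\begin{proof}
We may assume $N(m)\ge2$. A transversal of a largest fat frame has at least $N(m)-1$ cells. Call a cell poor if $M_\lambda(Q)<c_tf(\lambda m)$. For a number $s$, let $g(Q)=s$ if $Q$ is poor and $|Q|\ge e^{-4s}m$, and let $g(Q)=0$ otherwise. By (\ref{lowtail}), $\Ex e^g\le2$ when $c_t$ is small enough in terms of $s$.

Every poor cell, whatever its area, contributes at least $s$ to the sum in Proposition \ref{P:key}. So some transversal has at most $(CW(m)+Z)/s$ poor cells. Take $s=Ct$ and apply (G1).
\end{proof}

\begin{Proposition}\label{P:order}
There is $\beta\in[1/3,1/2)$ such that $cy^\beta\le f(y)\le\psi(y)\le Cy^\beta$ for $y\ge1$.
\end{Proposition}
\begin{proof}
Take $j=2$, $x=1$, $m=1/y$ and $\lambda=yy'$, where $y,y'\ge1$. Propositions \ref{P:upper} and \ref{P:tails} give
\[ f(yy')\le Cf(y')\big(\sqrt{\Ex N(m)\,\Ex W(m)}+1\big). \]
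By (\ref{EW}), $f(yy')\le Cf(y)f(y')$. The case $y'=1$ also shows that $\Ex N(m)\ge cf(y)$ for large $y$. Taking expectations in Proposition \ref{P:lower}, with $t$ a large constant, now gives $f(yy')\ge cf(y)f(y')$. This holds first for large $y,y'$, and then for all $y,y'\ge1$ by Lemma \ref{L:growth}.

Fekete's lemma, applied in both directions, shows that $f(y)/y^\beta$ is bounded above and below for some $\beta$. Lemma \ref{L:growth} gives $\beta\ge1/3$. Given that there are $n$ Poisson points, $M_\lambda^0$ has the law of $\kappa_n$. So (\ref{BS}) and (\ref{PZ}) give $\beta<1/2$.
\end{proof}

From now on we write $A=\lambda^{-\beta}M_\lambda$. The next lemma bounds $W$ in terms of $A$ itself.

\begin{Lemma}\label{L:quenched}
For $m\le x$ and $\lambda m\ge C$, we have $m^\beta W(m)\le CA+\Delta$, where $\Delta\ge0$ and $\Ex\Delta\le Cx^{1/4}m^{\beta-1/4}$.
\end{Lemma}
\begin{proof}
Let $l$ attain the maximum defining $W(m)$, and put $m^*=2^lm$. Then $W(m^*)=N(m^*)$. Proposition \ref{P:lower} with $t=2$ gives $(m^*)^\beta N(m^*)\le CA+C(m^*)^\beta(1+Z_l)$. Multiply by $2^{l(1/4-\beta)}\le1$, and take
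\[ \Delta=Cm^\beta\sum_{l:\,2^lm\le x}2^{l/4}(1+Z_l).\qedhere \]
\end{proof}

\section{Proof of Theorem \ref{T:1}}\label{sec:conv}

We compare $A=\lambda^{-\beta}M_\lambda$ with $B=(\lambda')^{-\beta}M_{\lambda'}$. The notation $\Ex_x,\Pr_x$ refers to a 2-marked Brownian pair of area $x$. Realize all areas on one pair by speeding up the Poisson process. Since $f(y)\le Cy^\beta$ for every $y>0$, changing the area from $x$ to $x'$ changes $A$ and $B$ by at most $C|x-x'|^\beta$ in mean. We refer to this as \emph{equicontinuity}.

\subsection{Passing to larger scales}

\begin{Lemma}\label{L:stable}
For each $\eps>0$ there are $L,\delta,C_\eps>0$ with the following property. Let $\rho\ge0$ and $\lambda m\ge1$, and suppose that $\Ex_y(A-\rho B)_+\le\delta m^\beta$ for all $y\le Lm$. Then in a Brownian pair of area $x\ge m$, with any number of marks,
\begin{equation}\label{stable}
A-\rho B\le\eps\big(A+m^\beta W(m)\big)+C_\eps m^\beta\big(\log(2+x/m)+Z\big).
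\end{equation}
In particular $\Ex(A-\rho B)_+\le C\eps x^\beta+C_\eps m^\beta\log(2+x/m)$.
\end{Lemma}
\begin{proof}
Let $\gamma$ be optimal for $A$, let $q$ be a large integer, and let $L$ be a power of 2. If $\gamma$ has fewer than $2q$ sites at scale $m$, then $\#\gamma\le CqT(m)$, and Lemma \ref{L:thin} gives (\ref{stable}).

Otherwise take $\gamma^*$ and $S$ from Lemma \ref{L:cover}(c). At most $L^{-1/4}W(m)$ cells of $S$ have area above $Lm$. The points of $\gamma^*$ in these cells are covered by $CqL^{-1/4}W(m)$ thin rectangles. Proposition \ref{P:upper} and (G1) give
\[ (1-1/q)A\le Cm^\beta\big(q^{1/2}L^{-1/8}W(m)+Z\big)+\sum_{|Q|\le Lm}A(Q). \]
Again by (G1), $\sum_QB(Q)\le B$. So the last sum is at most $\rho B+q^{-1}m^\beta\sum_Qg(Q)$, where
\[ g(Q)=qm^{-\beta}\big(A(Q)-\rho B(Q)\big)_+\ind_{|Q|\le Lm}. \]
Proposition \ref{P:tails} bounds $\Ex e^{2g}$ in terms of $q$ and $L$, while $\Ex g\le q\delta$. For small $\delta$, (U) and Proposition \ref{P:key} therefore give $\Ex_S\sum_Qg(Q)\le CW(m)+Z$. Choose $q$, then $L$, then $\delta$. The last assertion follows from (\ref{EW}).
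\end{proof}

The main remaining step is the following, proved in sections \ref{sec:graft}--\ref{sec:analysis}. Here $A$ and $B$ are computed at intensities $\lambda_n,\lambda_n'\to\infty$.

\begin{Proposition}\label{P:improve}
Let $\rho\ge0$ and $D=B-\rho A$. Suppose that $\Ex_xD_-\to0$ for every $x$. Suppose also that, for some $\eta\in(0,1)$, there are arbitrarily small $m$ such that for all large $n$
\begin{equation}\label{pattern}
\Pr_y(D\ge\eta m^\beta)\ge\eta\quad\text{for }m\le y\le(1+\eta)^2m .
\end{equation}
Then there is $\eta'>0$ such that $\Ex_x(D-\eta'A)_-\to0$ for every $x$.
\end{Proposition}

\subsection{Tools for grafting}\label{sec:graft}

Let $P$ be a pendant subtree of a 2-marked tree. Of the two other branches at its boundary point, the one not containing the first mark is its \emph{sibling}; let $s(P)$ be the sibling's mass. Call $P$ \emph{light} if $s(P)\ge|P|$. A pendant subtree strictly containing a light one has at least twice its mass. A tree of mass $a$ has at most $2a/\delta$ light subtrees of mass at least $\delta$.

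Let $\bN$ be the $\sigma$-finite measure on 2-marked Brownian trees whose mass has density $(2\pi a)^{-1/2}$. Let $\bn$ be the measure on 1-marked Brownian trees whose mass has density $(2\pi a^3)^{-1/2}$. Adding to $\bn$ a leaf from the unnormalized mass measure gives $\bN$. By (B) and the Dirichlet integral, adding $k$ such leaves to $\bN$ gives, on each shape, blocks with joint measure $\bN^{\otimes(2k+1)}$. Use this with one leaf in $P$ and one in its sibling, and divide by $|P|s(P)$. We obtain
\begin{equation}\label{factor}
\int\bN(d\TT)\sum_{P\text{ pendant}}H(\TT\setminus P,P)=\iint\mathbf O(dO)\,\bn(dP)\,H(O,P),\qquad H\ge0,
\end{equation}
for a $\sigma$-finite measure $\mathbf O$ on trees with a distinguished attachment point.

\begin{Lemma}\label{L:socket}
In any region $R$ of a 2-marked tree, the masses of the pendant subtrees $P\subset R$ with $s(P)\ge|R|/6$ have a finite sum, which is at least $|R|/6$.
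\end{Lemma}
\begin{proof}
Put $a=|R|/6$. A leaf lies in at most $|\TT|/a$ such subtrees, because their siblings are disjoint. So the sum is finite.

Root the tree at the first mark. Then $R$ has at most one lower boundary point. For leaves $z_1,z_2\in R$, consider the two branches at their last common ancestor. The pairs for which both branches have mass below $a$ have measure at most $2a|R|$. So do the pairs for which one branch contains the lower boundary point and has mass below $a$. For all remaining pairs, which have measure at least $|R|^2/3$, one branch is a subtree $P$ as in the statement. Each $P$ accounts for measure at most $2|P||R|$.
\end{proof}

\begin{Lemma}\label{L:light}
In a 2-marked pair, let $J(t)$ count the light subtrees of $\TT$ of mass at least $t^2$ that contain the first coordinates of at least $(\lambda t)^\beta$ points of the optimal set. Then
\[ \lim_{t\to0}\limsup_{\lambda\to\infty}\Ex\big(t^\beta J(t)-CA\big)_+=0, \]
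locally uniformly in the two masses.
\end{Lemma}
\begin{proof}
Let $\gamma$ be optimal and let $P$ be counted by $J(t)$. The points of $\gamma$ with first coordinate in $P$ are exactly those in a $\gamma$-rectangle $\hat P\times\hat P'$ with one boundary point, where $\hat P\supset P$. For $l\in\mathbb Z$ put $m_l=2^lt$, and let $r_l$ count the $P$ with $m_l/2\le|P||\hat P'|<m_l$.

The product $|P||\hat P'|$ at least doubles between strictly nested light subtrees. So for each $l$ the subtrees counted by $r_l$ are disjoint, and the rectangles $P\times\hat P'$ form a frame. Thus $\sum_{l\ge1}r_l\le CW(t)$.

For $l\le0$ with $\lambda m_l\ge C$, Proposition \ref{P:upper} gives $r_lt^\beta\le Cm_l^\beta(\sqrt{r_lW(m_l)}+Z_l)$, and therefore
\[ r_lt^\beta\le C2^{l\beta}m_l^\beta W(m_l)+Cm_l^\beta Z_l. \]
Apply Lemma \ref{L:quenched} and sum. All these values of $l$ together contribute at most $CA$ to $t^\beta J(t)$, plus an error of mean $O(t^{\beta-1/4})$.

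A smaller $l$ can contribute only if $T(C/\lambda)\ge(\lambda t)^\beta$. By Lemma \ref{L:thin} this has probability tending to zero, and in any case $J(t)\le2|\TT|/t^2$.
\end{proof}

\begin{Lemma}\label{L:double}
There is a constant $C_0\ge1$ with the following property. Let $P$ be a 1-marked Brownian tree and $\TT'$ an independent 2-marked one. Then, as $\lambda\to\infty$,
\[ \lambda^{-\beta}\sup_{V'\subset\TT'\text{ pendant}}\big(2M_\lambda(P\times V')-M_{C_0\lambda}(P\times V')\big)_+\to0\quad\text{in probability}. \]
\end{Lemma}
\begin{proof}
Consider first a single 1-marked Brownian pair. Combine Proposition \ref{P:upper} at intensity $\lambda$ with Lemma \ref{L:quenched} at intensity $C_0\lambda$. This gives $M_\lambda\le CC_0^{-\beta}M_{C_0\lambda}+\lambda^\beta\Delta$, where $\Ex\Delta$ is as small as we like if $m$ is small. Choose $C_0^\beta\ge2C$.

Now sample enough leaves in $\TT'$ that, with probability at least $1-\delta$, all blocks have mass below $\delta$. By (B), the first paragraph applies to each of the finitely many pendant subtrees cut out by the sample. Any pendant $V'$ either lies in one block, or has such a subtree as its hull and differs from it only within one block. The approximation error is at most $2T(\delta|P|)$ at intensity $C_0\lambda$. Use Lemma \ref{L:thin} and let $\delta\to0$.
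\end{proof}

The \emph{$K$-coupling} of two 2-marked Brownian trees is obtained by sampling $K$ more leaves in each and conditioning the two labeled shapes to be equal. Shapes are uniform, so the marginal laws are unchanged. The joint density with respect to the independent law is at most the number of shapes.

\begin{Lemma}\label{L:couple}
Given $H,\eps>0$, there is $K$ such that a $K$-coupled pair of area $y$ satisfies $A\ge Hy^\beta$ with probability at least $1-\eps$ whenever $\lambda y$ is large enough.
\end{Lemma}
\begin{proof}
The $K$ sampled points agree and have $2K+1$ cells. A Dirichlet vector is a normalized vector of i.i.d.\ gamma variables. So, with probability tending to 1 as $K\to\infty$, at least $cK$ cells have area at least $cy/K^2$. Given the masses, these are independent Brownian pairs. By (\ref{PZ}) and (G1), $A\ge cK^{1-2\beta}y^\beta$ with probability tending to 1. Since $\beta<1/2$, the claim follows.
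\end{proof}

\subsection{The construction}\label{sec:cons}

We now assume the hypotheses of Proposition \ref{P:improve}. Constants may depend on $\eta$ and $\rho$. Put $u=m^\beta$ and $\|\gamma\|=\lambda^{-\beta}\#\gamma$. The notation $o(1)$ refers to $n\to\infty$, followed by $m\to0$ through the values in (\ref{pattern}). Let $\omega$ be a 2-marked pair with its Poisson process, with both masses in a fixed compact subset of $(0,\infty)$. Let $\gamma$ be the optimal set for $A$.

\paragraph{Stage 1: choose sites.}
Put $C_1=60C_0$, and take the $k$ sites of $\gamma$ at scale $C_1^2m$. Proposition \ref{P:upper} and Lemma \ref{L:quenched} give $A\le Cu(\sqrt{kW}+Z)$ and $uW\le CA+\Delta$. Hence $uk\ge cA-\Delta$, where here and below $\Delta$ is a nonnegative error of mean $o(1)$.

At most $A/(C_2u)$ sites have $\|\gamma\cap F_i\|>C_2u$, and $O(u^{-1/2})$ sites have a side of mass above $u^{1/2}$. Take $C_2$ large and discard both kinds. We can keep sites $F_1,\dots,F_{k'}$ with
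\begin{equation}\label{sites}
c_1A-\Delta\le uk'\le A .
\end{equation}

Inside $F_i$ choose a rectangle $R\times R'$ with area between $C_1^2m$ and $3C_1^2m$. To find one, repeatedly cut a side into three regions at branchpoints of a fine sample, keeping the largest. Put $a=|R|/C_1$ and $a'=m/a$. Then $|R'|/3C_1\le a'\le|R'|/C_1$, and $a,a'\ge m$.

\paragraph{Stage 2: build two grafts.}
Build a 1-marked tree $P$ from five independent 2-marked Brownian trees $U_0,U_1,U_2,U_3,V$, with masses uniform on $[a,(1+\eta)a]$. The block $U_0$ leads from the mark to a branchpoint, where $U_3$ and $V$ are attached. The blocks $U_1$ and $U_2$ are attached at the far end of $V$. Build $P'$ in the same way using $a'$. For $h=1,2,3$, take $(U_h,U_h')$ to be $K$-coupled given its masses. All other choices are independent. The constant $K$ is chosen later.

Each block has density at most $Ca^{-1/2}$ with respect to $\bN$. Integrating out the three terminal leaves shows that
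\begin{equation}\label{density}
\text{the law of $P$ is at most }Ca^{-5/2}|P|^3\,\bn(dP)\le C|P|^{1/2}\,\bn(dP).
\end{equation}
The same holds for $P'$, and the constant does not depend on $K$. The joint law is at most $C_K$ times the product of the marginals.

\paragraph{Stage 3: insert them.}
Among the subtrees of $R$ in Lemma \ref{L:socket}, choose $P_0$ with probability proportional to its mass. Choose $P_0'\subset R'$ likewise. We make three new configurations.
\begin{itemize}
\item In $\tilde\omega$, both replacements are made: $P$ for $P_0$, and $P'$ for $P_0'$.
\item In $\omega_1$, only $P_0$ is replaced, by $P$ with its mass multiplied by $C_0$.
\item In $\omega_2$, only $P_0'$ is replaced, by $P'$ with its mass multiplied by $C_0$.
\end{itemize}
Old Poisson points are kept where both coordinates survive. Fresh Poisson processes are placed on $P\times\TT'$, $\TT\times P'$ and $P\times P'$. All three configurations use these same processes, run $C_0$ times faster in $\omega_1$ and $\omega_2$. By the choice of $C_1$, the inserted subtrees are light in all three.

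\subsection{Analysis of the construction}\label{sec:analysis}

Write $\bE$ for integration under $\bN\otimes\bN$, together with the Poisson process. Write $\Ex_i$ for the average over Stages 2 and 3 at site $i$, given $\omega$. Fix a compactly supported Lipschitz function $\chi:(0,\infty)\to[0,1]$. For $\eta'\in(0,1)$, to be chosen last, put
\[ \Phi=\chi(|\TT|)\chi(|\TT'|)\min\big(1,(\eta'A-D)_+\big),\qquad I=\bE[\Phi A]. \]
We shall show that $I\to0$. The construction is performed only when both masses lie in the support of $\chi$. The constants below do not depend on $\chi$ or $\eta'$, although the $o(1)$ terms may.

\paragraph{Step 1: change of measure.}
For nonnegative functions $H$,
\begin{align}
\bE\sum_i\Ex_iH(\omega_1,P)&\le C\,\bE\sum_{P\text{ light}}H(\omega,P),\label{one}\\
\bE\sum_i\Ex_iH(\tilde\omega,P,P')&\le C_K\,\bE\sum_{P,P'\text{ light}}H(\omega,P,P').\label{two}
\end{align}
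The analogue of (\ref{one}) holds for $\omega_2$.

To see this, note that a given $P_0$ lies in at most one site, where it is chosen with probability at most $6|P_0|/|R|$. The inserted tree has mass comparable to $|R|$. By (\ref{density}), the weight of replacing $P_0$ by $P$ is at most
\[ C|P_0||P|^{-1/2}\,\ind_{|P_0|\le C|P|}\,\ind_{|P|\le s(P_0)}\,\bn(dP). \]
This bound does not involve the Poisson points, and $s(P_0)$ is a function of $\TT\setminus P_0$. Apply (\ref{factor}), integrate out $P_0$ using
\[ \int|P_0|\,\ind_{|P_0|\le C|P|}\,\bn(dP_0)\le C|P|^{1/2}, \]
and apply (\ref{factor}) in reverse. This proves (\ref{one}). Doing the same in both trees proves (\ref{two}).

\paragraph{Step 2: $\Phi$ hardly changes.}
If $\omega^*$ is any of the three new configurations, then
\begin{equation}\label{Phi}
u\,\bE\sum_i\Ex_i|\Phi(\omega^*)-\Phi(\omega)|=o(1).
\end{equation}
Indeed, the masses change by at most $u^{1/2}$. The changes in $A$ and $B$ are bounded by their unmarked values on the deleted and inserted strips.

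The deleted strips have area $O(u^{1/2})$, so Lemma \ref{L:thin} bounds their values, uniformly in $i$, by a variable of $L^2$ norm $o(1)$. By (\ref{density}), the $\Ex_i$-mean value on $P\times\TT'$ is at most $C$ times the conditional mean, given $\TT'$, of the value for an independent Brownian tree of mass $u^{1/2}$ in place of $P$. This also has $L^2$ norm $o(1)$. The strip $\TT\times P'$ is treated symmetrically, and $P\times P'$ has mean value at most $C_Ku$. Now use $uk'\le A$ and the Cauchy--Schwarz inequality.

\paragraph{Step 3: five events.}
Define a finite measure by $\bQ(E)=u\,\bE[\Phi(\omega)\sum_i\Ex_i\ind_E]$. By (\ref{sites}), its total mass is between $c_1I-o(1)$ and $I$. For a constant $L$, consider the following events.
\begin{enumerate}
\item[$E_1$:] $D(V\times V')\ge\eta u$.
\item[$E_2$:] Consider the 22 products of a block of $P$ and a block of $P'$ other than $U_h\times U_h'$, $h=1,2,3$. Their unmarked $A$-values sum to at most $Lu$.
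\item[$E_3$:] $A(U_h\times U_h')\ge(2L+C_2+2)u$ for $h=1,2,3$.
\item[$E_4$:] In each of $\omega_1$ and $\omega_2$, the part of the optimal set on the inserted strip has $\|\cdot\|\le Lu$.
\item[$E_5$:] The normalized supremum in Lemma \ref{L:double} is at most $u$, both for $(P,\TT')$ and for $(P',\TT)$.
\end{enumerate}
Given $(\omega,i)$, the event $E_1$ has probability at least $\eta$, by (\ref{pattern}). The products in $E_2$ are Brownian pairs of area at most $4m$, so $E_2$ fails with probability at most $C/L$. Once $L$ is fixed, Lemma \ref{L:couple} provides $K$ such that $E_3$ fails with probability at most $\eta/4$ for large $n$.

For $E_4$, use (\ref{Phi}), (\ref{one}) and Lemma \ref{L:light} with $t^\beta=Lu$. The inserted mass is at least $m$, which exceeds $t^2$ for small $m$. By symmetry between the two trees,
\[ \bQ(E_4^c)\le Cu\,\bE[\Phi J(t)]+o(1)\le CI/L+o(1), \]
with $C$ independent of $K$.

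For fixed $m$, the law of $P$ given $(\omega,i)$ is bounded by a constant times $\bn$ restricted to a compact range of masses, and likewise for $P'$. So Lemma \ref{L:double} gives $\bQ(E_5^c)=o(1)$. Choosing $L$ large, and then $K$, we obtain
\begin{equation}\label{success}
\bQ(E_1\cap\dots\cap E_5)\ge cI-o(1).
\end{equation}

\paragraph{Step 4: the new optimal set uses $V\times V'$.}
Suppose all five events hold. Divide the optimal set $\tilde\gamma$ of $\tilde\omega$ into four parts: the old points $\gamma_0$; the points $\gamma_1$ with only the first coordinate new; the points $\gamma_2$ with only the second coordinate new; and the points $\gamma_{12}$ in $P\times P'$.

The set $\gamma_0\cup\gamma_1$ agrees in $\omega_1$. If $\gamma_1$ is nonempty, its second coordinates lie in a pendant subtree of $\TT'$ that contains no second coordinate of $\gamma_0$. Replace $\gamma_1$ by the optimal set, at intensity $C_0\lambda$, in the product of $P$ with that subtree. By (G2) and $E_5$,
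\[ \|\gamma_0\|+2\|\gamma_1\|\le A(\omega_1)+u\le A(\omega)+(L+1)u. \]
The second inequality follows from $E_4$, since the old points of the optimal set of $\omega_1$ agree in $\omega$. Averaging with the corresponding bound for $\gamma_2$ gives
\[ \|\gamma_0\|+\|\gamma_1\|+\|\gamma_2\|\le A(\omega)+(L+1)u . \]

Let $A_h$ be the $A$-value of $U_h\times U_h'$ when it is marked only at its attachment point. Thus $A_h\ge A(U_h\times U'_h)$. We may delete $\gamma\cap F_i$ from $\gamma$ and insert optimal sets for $A_1,A_2,A_3$. Hence $A(\tilde\omega)\ge A(\omega)-C_2u+\sum_hA_h$, and so
\[ \|\gamma_{12}\|\ge A_1+A_2+A_3-(L+C_2+1)u . \]
If $\gamma_{12}$ missed some $U_h\times U_h'$, then $E_2$ would give $\|\gamma_{12}\|\le A_1+A_2+A_3-A_h+Lu$, contradicting $E_3$. So $\tilde\gamma$ has a point in each of the three. These points and the first mark determine both ends of $V$ and of $V'$ as matched branchpoints. Therefore $V\times V'$ is a $\tilde\gamma$-rectangle.

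\paragraph{Step 5: counting.}
In any configuration, call a pair $(P,P')$ of light subtrees \emph{successful} if $25m\le|P||P'|\le100m$ and the following holds. Both subtrees can be cut into five blocks as in Stage 2, each with at least a tenth of that subtree's mass, so that $V\times V'$ is a rectangle of the optimal set and $D(V\times V')\ge\eta u$. Let $G$ be the number of successful pairs. Step 4, together with (\ref{success}), (\ref{Phi}) and (\ref{two}), gives
\begin{equation}\label{Glow}
cI-o(1)\le C_Ku\,\bE[\Phi G].
\end{equation}

Fix a rectangle $V\times V'$ for each successful pair. Each of these meets only boundedly many others. To see this, suppose those of $(P_1,P_1')$ and $(P_2,P_2')$ meet. Extend each rectangle by everything beyond it, as seen from the first mark. The extensions stay inside $P_1\times P_1'$ and $P_2\times P_2'$ respectively. They are rectangles of the optimal set with one boundary point, so they are nested, in the same direction in both trees. Thus, say, $|P_1|\le10|P_2|$ and $|P_1'|\le10|P_2'|$. The areas are comparable, so the corresponding masses are within a factor 40. Only boundedly many light subtrees are nested with a given one and have comparable mass. This proves the claim.

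We can therefore select $G/C$ separated rectangles $V\times V'$. Cut the shape of the optimal set at their boundary points, and at the branchpoints of the tree spanned by those points and the marks. This gives separated rectangles $Q$ that include the selected ones and contain the optimal set. By (G2), $A=\sum_QA(Q)$ and $B\ge\sum_QB(Q)$. Hence
\begin{equation}\label{DG}
D\ge\eta uG/C-\sum_QD(Q)_- .
\end{equation}

For fixed $m$, the last sum tends to zero in probability. Indeed, at each boundary point of a selected rectangle, all three branches have mass at least $m$ times a constant depending on $\chi$. So the $Q$ belong to a finite list that depends on the trees and on $m$, but not on $n$. Every listed rectangle is a product of blocks for finite subsamples of fixed sequences of random leaves. For each fixed choice of subsamples, (B) makes it a 1- or 2-marked Brownian pair given the masses. For 2-marked pairs, $\Ex D_-\to0$ by hypothesis. For 1-marked pairs this is trivial if $\rho=0$, and otherwise follows from equicontinuity and Lemma \ref{L:stable} applied to $A-B/\rho$.

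For fixed $m$, the count $G$ is bounded on $\{\Phi>0\}$. Also $D<\eta'A$ on that event. So (\ref{DG}) gives
\[ u\,\bE[\Phi G]\le C\eta'I+o(1). \]
Compare this with (\ref{Glow}), and choose $\eta'$ small. Since $I$ does not depend on $m$, we conclude that $I\to0$.

Now $(\eta'A-D)_+\le(\rho+\eta')A$, and $A$ is bounded in $L^2$. It follows that
\[ \bE\big[\chi(|\TT|)\chi(|\TT'|)(\eta'A-D)_+\big]\to0 \]
for every $\chi$. Equicontinuity gives $\Ex_x(\eta'A-D)_+\to0$ for every $x$. This proves Proposition \ref{P:improve}. \qed

\subsection{Completing the proof of Theorem \ref{T:1}}\label{sec:complete}

\paragraph{Convergence in mean.}
Take any sequences $\lambda_n,\lambda_n'\to\infty$. By equicontinuity, we may pass to a subsequence along which $\Ex_x(B-rA)_\pm$ converge for all $x>0$ and $r\ge0$. Let $\rho$ be the largest $r\ge0$ such that $\Ex_x(B-rA)_-\to0$ for every $x$. It exists, by continuity in $r$ and Proposition \ref{P:order}. Put $D=B-\rho A$ and $d(x)=\lim_n\Ex_xD_+$.

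Suppose that $d(m)/m^\beta$ does not tend to zero as $m\to0$. Then equicontinuity, the second moment bound from Proposition \ref{P:tails}, and the Paley--Zygmund inequality give (\ref{pattern}) for some $\eta>0$. Proposition \ref{P:improve} contradicts the maximality of $\rho$.

Thus $d(m)=o(m^\beta)$. For each $\eps$, all small $m$ and all large $n$, the hypothesis of Lemma \ref{L:stable} therefore holds with $A$ and $B$ interchanged. Letting $n\to\infty$, then $m\to0$, then $\eps\to0$, we find $\Ex D_+\to0$ for every area and number of marks. In particular $\rho>0$. Applying the lemma to $A-B/\rho$ gives the same conclusion for $D_-$. So $\Ex|B-\rho A|\to0$.

To identify $\rho$, fix $\eps$ and take $m=1$. Choose $n$ so large that Lemma \ref{L:stable} applies in both directions. With $\phi(y)=y^{-\beta}f(y)$, it gives
\[ |\phi(\lambda_n'x)-\rho\,\phi(\lambda_nx)|\le C\eps\quad\text{for all large }x. \]
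Hence $|1-\rho|\limsup_{y\to\infty}\phi(y)\le C\eps$. This limsup is positive and $\eps$ is arbitrary, so $\rho=1$.

The original sequences were arbitrary. So for each $j$ the variables $\lambda^{-\beta}M_\lambda$ are Cauchy in $L^1$. Call the limit $X_j$. It is almost surely positive by (\ref{lowtail}).

\paragraph{Almost sure convergence.}
Take $x=1$ and fix a small $\eps$. By what we have just proved, and equicontinuity, there is $y_0$ such that Lemma \ref{L:stable} applies with $\rho=1$, in both directions, whenever $\lambda m,\lambda'm\ge y_0$. We may take $y_0$ large enough for Lemma \ref{L:quenched}.

Put $\lambda_n=(1+\eps)^n$ and $m_n=y_0/\lambda_n$. Choose $\lambda_n'\ge\lambda_n$ growing so fast that $B\to X_j$ almost surely. The error terms in (\ref{stable}) and in Lemma \ref{L:quenched}, the latter applied to $B$, have summable means. So almost surely $|A-B|\le\eps(A+CB)+o(1)$ as $n\to\infty$. Since $M_\lambda$ is nondecreasing and $\eps$ is arbitrary, $\lambda^{-\beta}M_\lambda\to X_j$ almost surely.

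\paragraph{The limit of $\kappa_n$.}
Take $j=0$ and both masses 1, and put $X=X_0$. The first $n$ Poisson points form an i.i.d.\ sample, and the $n$th arrives at time $(1+o(1))n$. So $n^{-\beta}\kappa_n\to X$ almost surely. Monotonicity gives $\Ex\kappa_n^p\le C\,\Ex M_n^p\le C_pn^{p\beta}$, and hence convergence in every $L^p$.

Deleting finitely many points does not change $X$. By Kolmogorov's zero-one law, applied conditionally on the trees, $X$ is a function of $(\TT,\TT')$. Finally, $X\ge X_2$. By Lemma \ref{L:couple}, $X_2$ exceeds any given number with positive probability under some $K$-coupling. That coupling is absolutely continuous with respect to the independent law, so $X$ has unbounded support. \qed

\section{Proof of Theorem \ref{T:2}}\label{sec:046}

We use the description of the Brownian tree as a self-similar fragmentation \cite[Section 4]{bertoin}. In a 1-marked tree of mass 1, walk away from the mark, always entering the heavier branch. After a time change, the fractions $y$ of the remaining mass that split off form a Poisson process with intensity $dt\,\nu(dy)$, where
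\[ \nu(dy)=(y(1-y))^{-3/2}\,dy,\qquad0<y<1/2 . \]
No other mass is lost. Stop at the first fraction that is at least $s_0=1/16$. Given the process up to then, the subtrees already split off and the two branches at the stopping point are independent 1-marked Brownian trees.

\subsection{A greedy matching}

Put
\[ \bar\nu(s)=\nu[s,1/2)=\frac{2(1-2s)}{\sqrt{s(1-s)}},\qquad z(s)=2/\bar\nu(s). \]
A \emph{stem of level $s$} is the sequence of fractions occurring before the first one that is at least $s$. Its duration is exponential with rate $\bar\nu(s)$. If $y$ is its largest fraction, then $\Pr(y<t)=\bar\nu(s)/\bar\nu(t)$ for $t<s$, so $z(y)/z(s)$ is uniform on $(0,1)$. Given $y$, the parts before and after it are independent stems of level $y$.

In the stem of level $s_0$, give the largest fraction the empty word as its address. Recursively assign addresses beginning with $\mathsf L$ to the part before it, and with $\mathsf R$ to the part after it. Give the heavier and lighter branches at the stopping point the addresses 1 and 2. Let $a_w$ be the mass of the subtree with address $w$.

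Do this in both trees and match subtrees with equal addresses. The matching preserves their order along the paths, so agreeing sets in the matched subtrees combine into an agreeing set. Thus $f_1(y)\ge\sum_w\Ex f_1(ya_wa_w')$. By section \ref{sec:complete}, $y^{-\beta}f_1(y)$ has a positive finite limit. Fatou's lemma gives
\[ \sum_w(\Ex a_w^\beta)^2\le1 . \]
Since $a_w\le1$, it suffices to show that $\sum_w(\Ex a_w^b)^2>1$ for $b=0.46$.

\subsection{The calculation}

Let $\sigma(s)$ be the $b$th moment of the product of the factors $1-y$ over a stem of level $s$. The exponential formula for Poisson processes gives
\[ \sigma(s)=\frac{\bar\nu(s)}{\Lambda(s)},\qquad\Lambda(s)=\bar\nu(s)+\int_0^s\big(1-(1-y)^b\big)\,\nu(dy). \]

\paragraph{The two final branches.}
We have $\Ex a_i^b=I_i/\Lambda(s_0)$ for $i=1,2$, where $I_1$ and $I_2$ are the $\nu$-integrals of $(1-y)^b$ and $y^b$ over $[s_0,1/2)$. Let $p_k$ and $q_k$ be the Taylor coefficients of $(1-y)^{-3/2}$ and $(1-y)^{b-3/2}$. Then
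\begin{align*}
I_1&=\sum_{k\ge0}q_k\,\frac{2^{1/2-k}-16^{1/2-k}}{k-1/2}>6.482,\\
I_2&=\sum_{k\ge0}p_k\,\frac{2^{0.04-k}-16^{0.04-k}}{k-0.04}>3.331,\\
\Lambda(s_0)&=\frac{28}{\sqrt{15}}+\sum_{k\ge1}(p_k-q_k)\,\frac{16^{1/2-k}}{k-1/2}<7.469 .
\end{align*}
The first two series have positive terms, and the terms with $k\le12$ suffice. In the third, $28/\sqrt{15}<7.2296$, the terms with $k\le3$ sum to less than $0.2390$, and the rest sum to less than $10^{-4}$. Hence
\begin{equation}\label{final}
(\Ex a_1^b)^2+(\Ex a_2^b)^2>0.9520 .
\end{equation}

\paragraph{The stem.}
With $z=z(y)$ we have $z^2=y(1-y)/(1-2y)^2$ and $dz=\frac12z^2\nu(dy)$. Direct calculation gives $z^2/y\le1+3z^2$ and $y/(1-y)\le z^2$. The latter implies $1-(1-y)^b\le bz^2$, and so $\sigma(y)\ge1/(1+bz^2)$. Therefore
\[ y^b\sigma(y)\ge z^{2b}e^{-4bz^2},\qquad(1-y)^b\sigma(y)\ge e^{-2bz^2}. \]

Let $w$ be a word of length $d$, and let $y_1>\dots>y_{d+1}$ be the successive maxima leading to it. Then $z_i:=z(y_i)=z_0\xi_1\cdots\xi_i$, where the $\xi_i$ are independent and uniform on $(0,1)$, and $z_0^2=z(s_0)^2=15/196$. Multiplying the factors that precede the subtree at $w$ gives
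\begin{align*}
\Ex a_w^b&=\Ex\Big[y_{d+1}^b\sigma(y_{d+1})\prod_{i:\,w_i=\mathsf R}(1-y_i)^b\sigma(y_i)\Big]\\
&\ge\Ex\Big[z_{d+1}^{2b}\exp\Big(-4bz_{d+1}^2-2b\sum_{i\le d}z_i^2\Big)\Big].
\end{align*}
Bias each $\xi_i$ by $\xi_i^{2b}$. The mean of $\xi_i^2$ becomes $(1+2b)/(3+2b)<1/2$, so the exponent has mean at least $-2bz_0^2$. By Jensen's inequality,
\[ \Ex a_w^b\ge z_0^{2b}e^{-2bz_0^2}(1+2b)^{-d-1}. \]
There are $2^d$ words of length $d$, so the stem contributes at least
\[ \frac{z_0^{4b}e^{-4bz_0^2}}{(1+2b)^2-2}>\frac{0.09399\times0.8686}{1.6864}>0.0484 . \]
Together with (\ref{final}), this makes the total greater than 1. So $\beta>0.46$. \qed

\section{Analogies with increasing subsequences}

For a uniform permutation, the length of the longest increasing subsequence divided by $\sqrt n$ has a deterministic limit. Theorem \ref{T:1} confirms the contrast predicted in \cite{aldous}: for common subtrees, the randomness of the large-scale geometry survives in the limit.

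A closer analogue is the longest increasing subsequence of a permutation sampled from a Brownian separable permuton. For that model, Adhikari, Borga, Budzinski, Da Silva and S\'enizergues \cite{ABBDS} prove an almost sure scaling limit and identify the exponent. There the optimum satisfies a recursion along a single given tree. Here the correspondence between the two trees is itself being optimized, and our argument does not produce an equation for $\beta$.

\end{document}
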